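\documentclass[11pt]{article}

\usepackage{latexsym,amssymb,amsmath}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\def\bp{\noindent{\it Proof.}\ }
\def\bpp#1{\smallskip\noindent{\it Proof of #1.}\ }
\def\ep{\nopagebreak\hfill\rule{2mm}{2mm}\medskip}

\def\Hom{{\rm Hom}}
\def\Mat{{\rm Mat}}
\def\Rep{{\rm Rep}\,}
\def\Tr{{\rm Tr}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\A{{\cal A}}
\def\B{{\cal B}}
\def\H{{\cal H}}
\def\Y{{\cal Y}}
\def\eps{\varepsilon}
\def\act{\triangleright}

\begin{document}

\title{\bf Fiber Functors of Quantum $SU(N)$,\\
Arithmeticity and Equiangular Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
For positive $q\ne1$ we show that every unitary fiber functor on the
representation category of $SU_q(N)$ is induced from a Levi subgroup,
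and is of Kac type on each block of size at least three. Hence, unless
$q^2+q^{-2}$ is an integer, all compact quantum groups monoidally
equivalent to $SU_q(N)$, and all its ergodic actions without nontrivial
equivariant vector bundles, come from blocks of size one and two. We
then show that the arithmetic exception does occur. Suitable systems of
$n^2$ equiangular lines in $\C^n$ give quantum groups of Kac type
monoidally equivalent to $SU_q(3)$, where $q^2+1+q^{-2}=n$. Their duals
have property~(T).
\end{abstract}

\section*{Introduction}

Much of the geometry of a quantum homogeneous space is recorded by its
equivariant vector bundles. Neshveyev and Tuset~\cite{NT1} developed
the $K$-theory and index theory of such bundles, and identified the
bundles on a quotient by a quantum subgroup with the representations of
that subgroup. An ergodic action need not be a quotient, and the first
case to understand is that of actions with only trivial bundles, so
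that the equivariant $K_0$-group is $\Z$. These actions correspond to
the unitary fiber functors on the representation
category~\cite{BRV,DY}. The same functors produce all compact quantum
groups with the given representation category. In this paper we
determine their structure for $SU_q(N)$, for all $N$ and all positive
$q\ne1$.

For $N=2$ the functors were classified in~\cite{B,BRV}. They give the
free orthogonal quantum groups. In higher rank Neshveyev and
Yamashita~\cite{NY1,NY2} proved that the functors preserving classical
dimensions factor through the maximal torus. Their proof depends on
amenability of the classical dimension function. The same restriction
on dimensions is made in the algebraic classification for $SL(3)$
in~\cite{O}. Functors of larger dimension can be assembled from rank
one by gluing Hecke symmetries~\cite{G,MM}. To our knowledge it was not
known whether there are any others. In particular, it was not known
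whether for some $q\ne1$ and $N\ge3$ there is a functor of Kac type,
that is, one whose dimension function is the quantum dimension. By a
theorem of Arano~\cite{A}, such a functor for $N=3$ gives a discrete
quantum group with property~(T). The only earlier Kac type functor in
higher rank with $q\ne1$ that we know of is the sporadic one in type
$B_2$ attached to the Higman--Sims graph~\cite{Ja,K2}. Other quantum
groups with property~(T) are constructed in~\cite{VV}.

In Section~\ref{s1} we associate with a fiber functor an algebra with
an invariant state. In Section~\ref{s2} we prove the main result,
Theorem~\ref{main}. Every unitary fiber functor factors through a
unique Levi subgroup $S(U_q(N_1)\times\dots\times U_q(N_k))$ with
indecomposable blocks, and every block with $N_i\ne2$ is of Kac type.
It follows that all $N_i\le2$ unless $q^2+q^{-2}$ is an integer. For
example, if $q+q^{-1}<3$ and $q^2+q^{-2}\ne3,4,5,6$, then for every $N$
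all unitary fiber functors come from the maximal torus. The theorem is
modelled on the dichotomy of Nevo and Zimmer~\cite{NZ} for stationary
actions of higher rank Lie groups, see also~\cite{BH}. From there we
borrow the idea of averaging in a singular direction, although we use
none of the results. In Section~\ref{s3} we construct Kac type functors
for $SU_q(3)$ from the equiangular lines of Zauner's
conjecture~\cite{Z}, and verify an explicit example with
$q^2+q^{-2}=6$. Finally we return to equivariant vector bundles.

We do not classify the Kac type functors, nor the ways in which given
blocks can be combined, and we do not treat the other Lie types. Our
construction gives Kac type functors for infinitely many $q$ only
conditionally on Zauner's conjecture.

\section{Fiber functors} \label{s1}

\subsection{Hecke symmetries}

We assume $q>1$, as $q$ and $q^{-1}$ give isomorphic quantum groups.
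Put $\kappa=q-q^{-1}$ and $[k]=(q^k-q^{-k})/\kappa$. We write $G$ for
either $U_q(N)$ or $SU_q(N)$, and $\A$ for its Hopf $*$-algebra. We
refer to~\cite{NT2} for background. The matrix coefficients of a finite
dimensional unitary representation $W$ are denoted by $u^W_{ab}$. For
the fundamental representation $V=\C^N$ we write simply $u_{ab}$. The
selfadjoint operator $R_0$ on $V\otimes V$ given by
\begin{equation} \label{eR}
\begin{aligned}
R_0(e_a\otimes e_b)&=q^{\delta_{ab}}e_b\otimes e_a
+\kappa 1_{a<b}\,e_a\otimes e_b,\\
R_0^{-1}(e_a\otimes e_b)&=q^{-\delta_{ab}}e_b\otimes e_a
-\kappa 1_{a>b}\,e_a\otimes e_b
\end{aligned}
\end{equation}
is an intertwiner. It satisfies the braid relation and
$R_0-R_0^{-1}=\kappa$. Let $p_j\in B(V)$ be the projection onto the
span of $e_1,\dots,e_j$.

Let $F$ be a unitary fiber functor on $\Rep G$. We suppress the
unitaries $F(W)\otimes F(W')\to F(W\otimes W')$, and put
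$$
E=F(V),\qquad R=F(R_0).
$$
Let $r_W\colon\C\to\bar W\otimes W$ and
$\bar r_W\colon\C\to W\otimes\bar W$ be standard solutions of the
conjugate equations. There is a positive invertible operator $\rho_W$
on $F(W)$ such that
$$
F(\bar r_W)^*(Y\otimes1)F(\bar r_W)=\Tr(\rho_WY),\qquad
F(r_W)^*(1\otimes Y)F(r_W)=\Tr(\rho_W^{-1}Y).
$$
Put $\tau_W=\Tr(\rho_W\,\cdot)$ and
$\tau_\pm=\Tr(\rho_V^{\pm1}\,\cdot)$. For the forgetful functor we
write $\tau^0_W$ instead of $\tau_W$. In that case $\rho_V$ is diagonal
with entries
$$
w_a=q^{2a-N-1},\qquad 1\le a\le N.
$$
Partial categorical traces are preserved by $F$, so (\ref{eR}) gives
\begin{equation} \label{etrace}
\tau_\pm(1)=[N],\qquad
(\iota\otimes\tau_+)(R)=(\tau_-\otimes\iota)(R)=q^N1.
\end{equation}
We have $\dim E\le[N]$, with equality if and only if $\tau_+=\tau_-$,
that is, $\rho_V=1$. Then $\dim F(W)=\dim_qW$ for all $W$, and $F$ is
said to be of {\it Kac type}.

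Define linear maps $L$ and $L'$ on $B(E)$ by
$$
L(Y)=(\iota\otimes\tau_+)(R(1\otimes Y)),\qquad
L'(Y)=(\tau_-\otimes\iota)(R(Y\otimes1)).
$$

\begin{lem} \label{inverse}
The map $L$ is invertible, $\tau_-L=q^N\tau_+$, and $L'L(Y)-Y\in\C1$
for all $Y\in B(E)$.
\end{lem}

\bp The identity $\tau_-L=q^N\tau_+$ follows from (\ref{etrace}). Put
$$
L''(Y)=(\tau_-\otimes\iota)(R^{-1}(Y\otimes1))=L'(Y)-\kappa\tau_-(Y)1.
$$
It is enough to show that $L''L=\iota$. The maps
$Y\mapsto(Y\otimes1)F(\bar r_V)$ and $Y\mapsto(1\otimes Y)F(r_V)$
identify $B(E)$ with $F(V\otimes\bar V)$ and with $F(\bar V\otimes V)$.
Under these identifications $L$ and $L''$ become the images under $F$
of the morphisms
\begin{align*}
(\iota\otimes\iota\otimes\bar r_V^*)(\iota\otimes R_0\otimes\iota)
(r_V\otimes\iota\otimes\iota)&\colon V\otimes\bar V\to\bar V\otimes V,\\
(r_V^*\otimes\iota\otimes\iota)(\iota\otimes R_0^{-1}\otimes\iota)
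(\iota\otimes\iota\otimes\bar r_V)&\colon\bar V\otimes V\to V\otimes\bar V.
\end{align*}
So we may assume that $F$ is the forgetful functor. By (\ref{eR}) the
matrix units $e_{ab}$ with $a\ne b$ and the projections $p_j$ are then
eigenvectors of $L$, with eigenvalues $w_b$ and $q^{2j-N}$. They are
also eigenvectors of $L''$, with the inverse eigenvalues, and they span
$B(V)$. \ep

The unitary part of the braiding defines a unitary monoidal equivalence
between $\Rep G$ and the same category with reversed tensor
product~\cite[Section 3]{D}. It fixes $V$ and $R_0$. Composing $F$ with
it and flipping tensor factors, we get the {\it reversed functor}. It
has the same space $E$, while $R$ is replaced by $R_{21}$, and the
pairs $\tau_+,\tau_-$ and $L,L'$ are interchanged.

\subsection{Invariant states}

Suppose $\B$ is a unital $*$-algebra with unitaries
$s^W\in B(F(W),W)\otimes\B$ such that
\begin{equation} \label{elink}
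Ts^W=s^{W'}F(T)\ \ \hbox{for}\ \ T\in\Hom_G(W,W'),\qquad
s^{W\otimes W'}=s^W_{13}s^{W'}_{23}.
\end{equation}
Then $\A$ acts on $\B$ from the left by the Miyashita--Ulbrich action
$$
u^W_{ab}\act x=\sum_is^W_{ai}\,x\,(s^W_{bi})^*.
$$
A state $\lambda$ on $\B$ is {\it invariant} if
$\lambda(u^W_{ab}\act x)=\delta_{ab}\lambda(x)$. For such a state
\begin{equation} \label{eiso}
\sum_a\lambda\big((u^W_{ab'}\act x')^*(u^W_{ab}\act x)\big)
=\lambda\big(u^W_{b'b}\act(x'^*x)\big)=\delta_{bb'}\lambda(x'^*x).
\end{equation}
By a {\it model} of $F$ we mean such an algebra together with a
faithful invariant state.

\begin{lem}
Every unitary fiber functor has a model.
\end{lem}

\bp The linking algebra $\B_F$ of \cite{BRV} is a dense $*$-subalgebra
of a unital C$^*$-algebra, spanned by the entries of unitaries $s^W$
satisfying (\ref{elink}). Let $\varphi$ be any state on this
C$^*$-algebra. For $x\in\B_F$ the operators
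$(\iota\otimes\varphi)(s^W(1\otimes x)s^{W*})$ are natural in $W$ and
uniformly bounded, so they define an element
$\tilde x\in\ell^\infty(\hat G)$. The map $x\mapsto\tilde x$ is unital
and positive. By (\ref{elink}) it sends $u^W_{ab}\act x$ to the slice
of $\hat\Delta(\tilde x)$ by $u^W_{ab}$ in the second leg. Since $G$ is
coamenable, $\ell^\infty(\hat G)$ has an invariant
mean~\cite{NT2,BT}. Its value on $\tilde x$ defines an invariant state
$\lambda$.

The left ideal $\{x\,|\,\lambda(x^*x)=0\}$ is stable under $\A$ by
(\ref{eiso}). The identity
$$
x\,(s^W_{bi})^*=\sum_a(s^W_{ai})^*(u^W_{ab}\act x)
$$
shows that it is a two-sided ideal. So it is the kernel of the
GNS-representation, and the quotient of $\B_F$ by it is a model. \ep

Fix a model. Let $\H$ be the completion of $\B$ in the norm
$\|x\|=\lambda(x^*x)^{1/2}$. By (\ref{eiso}) the algebra $\A$ acts on
$\H$ by bounded operators, and each matrix $(u^W_{ab})$ acts
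isometrically on $W\otimes\H$. Write $s=s^V$, and for $Y\in B(E)$ put
$$
\widehat Y=s(Y\otimes1)s^*\in\Mat_N(\B),\qquad
\lambda_a(Y)=\lambda(\widehat Y_{aa}).
$$
Then $Y\mapsto\widehat Y$ is an injective unital $*$-homomorphism, and
$\lambda_1,\dots,\lambda_N$ are states on $B(E)$.

Applying (\ref{elink}) to $\bar r_W$ we get
$(\tau^0_W\otimes\iota)(s^W(Z\otimes1)s^{W*})=\tau_W(Z)1$ for
$Z\in B(F(W))$. In particular,
\begin{equation} \label{etau}
\tau_+=\sum_aw_a\lambda_a.
\end{equation}
It also follows that for any morphisms
$A,A'\colon W\otimes V\to V\otimes W$ the map
$$
\Theta(Y)=(\iota\otimes\tau_W)\big(F(A)(1\otimes Y)F(A')^*\big)
$$
on $B(E)$ satisfies
\begin{equation} \label{etransfer}
\widehat{\Theta(Y)}=(\iota\otimes\tau^0_W\otimes\iota)
\big(A\,(u^W\act\widehat Y)\,A'^*\big).
\end{equation}
Here $u^W\act\widehat Y\in B(W\otimes V)\otimes\B$ has the entry
$u^W_{vv'}\act\widehat Y_{cd}$ in row $(v,c)$ and column $(v',d)$. For
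$A=R_0$ and $A'=1$ this reads
\begin{equation} \label{eL}
\widehat{L(Y)}_{ab}=\sum_cq^{\delta_{ac}}w_c\,u_{cb}\act\widehat Y_{ac}
+\kappa\sum_{c>a}w_c\,u_{ab}\act\widehat Y_{cc}.
\end{equation}
Applying $\lambda$ we get
$\lambda_aL=qw_a\lambda_a+\kappa\sum_{c>a}w_c\lambda_c$, and hence
\begin{equation} \label{eeigen}
\lambda_NL=q^N\lambda_N,\qquad
(\lambda_a-\lambda_{a+1})L=q^{2a-N}(\lambda_a-\lambda_{a+1})\ \
\hbox{for}\ \ a<N.
\end{equation}

\section{Rigidity} \label{s2}

\subsection{Levi subgroups}

Call a projection $P\in B(E)$ {\it invariant} if
$R(E\otimes PE)\subset PE\otimes E$. In leg notation this means
$(1-P_1)RP_2=0$. We say that $F$ is {\it decomposable} if there is an
invariant projection $P\ne0,1$. Taking adjoints we see that $1-P$ is
then invariant for the reversed functor.

\begin{lem} \label{split}
Let $P\ne0,1$ be an invariant projection. Then in any model
$\widehat P=p_j\otimes1$ for some $0<j<N$, and $F$ is not of Kac type.
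\end{lem}

\bp By comparing dimensions we have $R(E\otimes PE)=PE\otimes E$, so
$(1-P_2)R^{-1}P_1=0$. Taking adjoints and using $R^{-1}=R-\kappa$ we
get $P_1R(1-P_2)=\kappa P_1(1-P_2)$. Therefore
$$
RP_2=P_1RP_2=P_1R-\kappa P_1(1-P_2).
$$
By (\ref{etrace}) it follows that $L(P)=\theta P$, where
$\theta=q^N-\kappa\tau_+(1-P)<q^N$.

Put $x_a=\lambda_a(P)$. By (\ref{etau}) not all $x_a$ vanish. By
(\ref{eeigen}) we have $x_N=0$, and $x_a=x_{a+1}$ unless
$\theta=q^{2a-N}$. So $\theta=q^{2j-N}$ for some $0<j<N$, and
$x_1=\dots=x_j$, while $x_a=0$ for $a>j$. Now
$$
\tau_+(1-P)=\kappa^{-1}(q^N-q^{2j-N})=\sum_{a>j}w_a,
$$
so $\tau_+(P)=\sum_{a\le j}w_a$, and (\ref{etau}) gives
$x_1=\dots=x_j=1$. Since $\widehat P$ is a projection,
$x_a=\sum_b\|\widehat P_{ba}\|^2$. Thus the last $N-j$ columns of
$\widehat P$ vanish. Similarly the first $j$ columns of $1-\widehat P$
vanish. Hence $\widehat P=p_j\otimes1$.

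Finally, $q^N\tau_+(P)=\tau_-L(P)=q^{2j-N}\tau_-(P)$, so
$\tau_+\ne\tau_-$. \ep

A decomposition $N=N_1+\dots+N_k$ splits $V$ into subspaces
$V_1,\dots,V_k$ spanned by consecutive basis vectors. Setting the
off-diagonal blocks of $(u_{ab})$ equal to zero defines a {\it Levi
subgroup} $H\subset G$. It is $U_q(N_1)\times\dots\times U_q(N_k)$, or
its subgroup of determinant one. If $F_H$ is a unitary fiber functor on
$\Rep H$, its {\it blocks} $F_i$ are its compositions with the
pull-back functors $\Rep U_q(N_i)\to\Rep H$. We say that $F$ is {\it
induced from} $F_H$ if it is the composition of $F_H$ with restriction.
In this case $R$ is obtained by gluing the Hecke symmetries of the
blocks, as in \cite{G,MM}, along unitaries
$F_H(V_i)\otimes F_H(V_l)\to F_H(V_l)\otimes F_H(V_i)$.

\begin{lem} \label{factor}
Suppose $E=E_1\oplus\dots\oplus E_k$ is an orthogonal decomposition
such that in some model $s=s_1\oplus\dots\oplus s_k$ with
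$s_i\in B(E_i,V_i)\otimes\B$. Then $F$ is induced from a functor $F_H$
with $F_H(V_i)=E_i$. Moreover, $(\B,\lambda)$ is a model of each block
$F_i$, with $s_i$ as the unitary attached to the fundamental
representation.
\end{lem}

\bp Call an operator $T\colon W\to W'$ between representations of $G$
{\it good} if $s^{W'*}Ts^W$ has scalar entries. Good operators are
closed under linear combinations, compositions, adjoints and tensor
products. They include the $G$-intertwiners and the projections onto
the spaces $V_i$. We claim that every $H$-intertwiner is good.

First let $W=W'=V^{\otimes m}$. Good projections cut this space into
the $H$-modules $V_{i_1}\otimes\dots\otimes V_{i_m}$. For $i\ne l$ the
flip $V_i\otimes V_l\to V_l\otimes V_i$ is a block of $R_0$, so it is
good. Thus each of these modules is isomorphic, by a good intertwiner,
to a module $V_1^{\otimes m_1}\otimes\dots\otimes V_k^{\otimes m_k}$.
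For different tuples $(m_1,\dots,m_k)$ the latter modules are disjoint.
By Schur--Weyl duality~\cite{Ji} thei𝐫 endomorphism algebras are
generated by copies of $R_0$. This proves the claim for
$V^{\otimes m}$.

In general we may assume that $W$ and $W'$ are irreducible and have the
same central character. After tensoring on the left with a power of the
determinant representation, which is trivial if $G=SU_q(N)$, both embed
into the same $V^{\otimes m}$. Tensoring on the left does not change
$s^{W'*}Ts^W$, so the claim follows.

The formula $F_H(T)\otimes1=s^{W'*}Ts^W$ therefore defines a unitary
tensor functor on the full subcategory of $\Rep H$ consisting of
restrictions. Every representation of $H$ is a summand $pW$ of a
restriction, so $F_H$ extends to $\Rep H$. The unitaries
$s^{pW}=ps^W=s^WF_H(p)$ satisfy (\ref{elink}) for $F_H$, and $\lambda$
is invariant for them. So $(\B,\lambda)$ is a model of $F_H$, and hence
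of its blocks. \ep

\subsection{Indecomposable functors}

A functor of Kac type is indecomposable by Lemma~\ref{split}. The
converse fails for $N=2$, but only there.

\begin{thm} \label{rigid}
If $N\ne2$, then every indecomposable unitary fiber functor on $\Rep G$
is of Kac type.
\end{thm}

For $N=1$ there is nothing to prove, so we assume $N\ge3$. In the next
three lemmas $F$ is indecomposable and a model is fixed.

\begin{lem} \label{faithful}
The state $\lambda_N$ is faithful.
\end{lem}

\bp Consider $\Theta(Y)=(\iota\otimes\tau_+)(R(1\otimes Y)R)$. Since
$R_0(e_N\otimes e_c)=q^{\delta_{cN}}e_c\otimes e_N$, formula
(\ref{etransfer}) gives
$$
\widehat{\Theta(Y)}_{NN}
=\sum_cq^{2\delta_{cN}}w_c\,u_{cc}\act\widehat Y_{NN}.
$$
So $\lambda_N\Theta$ is a multiple of $\lambda_N$. Let $1-P$ be the
support of $\lambda_N$. Then $\lambda_N(\Theta(P))=0$, whence
$(1-P)\Theta(P)(1-P)=0$. As $\tau_+$ is faithful, this means that
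$(1-P_1)RP_2=0$. Thus $P$ is invariant. Since $P\ne1$, we get $P=0$.
\ep

Put
$$
\H_0=\{\xi\in\H\,|\,u_{cN}\act\xi=0\ \hbox{for all}\ c<N\},\qquad
\Y=\{Y\in B(E)\,|\,\widehat Y_{ab}\in\H_0\ \hbox{for all}\ a,b\}.
$$
Because $R_0$ is an intertwiner, we have
\begin{equation} \label{ecomm}
u_{cN}u_{ab}=q^{\delta_{bN}}\big(q^{-\delta_{ac}}u_{ab}u_{cN}
-\kappa1_{a<c}\,u_{cb}u_{aN}\big).
\end{equation}
So the left ideal of $\A$ generated by the elements $u_{cN}$, $c<N$, is
stable under right multiplication by all $u_{ab}$. In particular, the
$u_{ab}$ preserve $\H_0$. Note also that
\begin{equation} \label{edefect}
\sum_{c<N}\|u_{cN}\act\xi\|^2=\|\xi\|^2-\|u_{NN}\act\xi\|^2\ \
\hbox{for}\ \ \xi\in\H.
\end{equation}

\begin{lem} \label{agree}
The states $\lambda_1,\dots,\lambda_N$ agree on $\Y$.
\end{lem}

\bp The space $\Y$ is stable under $L$ by (\ref{eL}). Suppose
$Y\in\Y$ and $L(Y)=\theta Y$ with $0<\theta\le q^{N-2}$. For $b=N$
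formula (\ref{eL}) reduces to
$$
\theta\,\widehat Y_{aN}=q^{N-1+\delta_{aN}}u_{NN}\act\widehat Y_{aN}.
$$
By (\ref{edefect}) the element $u_{NN}$ acts isometrically on $\H_0$.
Hence $\widehat Y_{aN}=0$ for all $a$, so
$\lambda_N(Y^*Y)=\sum_a\|\widehat Y_{aN}\|^2=0$. By
Lemma~\ref{faithful} we get $Y=0$. Thus for every $a<N$ the map
$L-q^{2a-N}$ is bijective on $\Y$. By (\ref{eeigen}) the functional
$\lambda_a-\lambda_{a+1}$ vanishes on its image. \ep

We next produce elements of $\Y$ by averaging over large symmetric
powers.

\begin{lem} \label{average}
We have $\lambda_1=\dots=\lambda_{N-1}$ on $B(E)$.
\end{lem}

\bp Let $R^{(i)}$ denote $R_0$ acting in the legs $i,i+1$ of a tensor
power of $V$. Let $W_m\subset V^{\otimes m}$ be the $q$-symmetric
power, that is, the subspace where all $R^{(i)}$ equal $q$. It has an
orthonormal basis of weight vectors $v^m_\beta$, indexed by
$\beta\in\Z_+^{N-1}$ with $|\beta|\le m$. The vector $v^m_\beta$ is the
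normalization of
\begin{equation} \label{esym}
\sum q^{-{\rm inv}(a_1,\dots,a_m)}e_{a_1}\otimes\dots\otimes e_{a_m},
\end{equation}
where the sum is over the words containing each letter $a<N$ exactly
$\beta_a$ times, and ${\rm inv}$ is the number of inversions. Write
$u^m_{\beta\gamma}$ for the corresponding matrix coefficients. The
state $\tau^0_{W_m}/\dim_qW_m$ is diagonal in this basis, with weights
$$
\pi_m(\beta)={\rm const}\cdot\prod_{a<N}q^{-2(N-a)\beta_a}.
$$
As $m\to\infty$, the distributions $\pi_m$ converge in
$\ell^1(\Z_+^{N-1})$ to a product of geometric distributions.

By the braid relation $(R^{(1)})^{-1}\cdots(R^{(m)})^{-1}$ restricts to
a morphism
$$
\sigma_m\colon W_m\otimes V\to V\otimes W_m.
$$
The operator $\sigma_m^*\sigma_m$ is the inverse of a Jucys--Murphy
element. Its eigenvalues on the two components of $W_m\otimes V$ are
$q^{-2m}$ and $q^2$, so $\|\sigma_m\|=q$. The completely positive maps
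$$
\Theta_m(Y)=\frac{1}{\dim_qW_m}(\iota\otimes\tau_{W_m})
\big(F(\sigma_m)(1\otimes Y)F(\sigma_m)^*\big)
$$
therefore have norm at most $q^2$. From now on $m$ runs through a
subsequence along which they converge to a map $\Theta_\infty$ on
$B(E)$.

Let $\eps_1,\dots,\eps_{N-1}$ be the standard basis of $\Z^{N-1}$, and
put $\eps_N=0$. Denote by $\sigma_m(a,\beta,c)$ the coefficient of
$e_a\otimes v^m_\beta$ in
$\sigma_m(v^m_{\beta+\eps_a-\eps_c}\otimes e_c)$, or zero if an index
is out of range. Since $\sigma_m$ preserves weights, (\ref{etransfer})
gives
\begin{equation} \label{eTheta}
\widehat{\Theta_m(Y)}_{ab}=\sum_\beta\pi_m(\beta)\sum_{c,d}
\sigma_m(a,\beta,c)\,\overline{\sigma_m(b,\beta,d)}\;
u^m_{\beta+\eps_a-\eps_c,\,\beta+\eps_b-\eps_d}\act\widehat Y_{cd}.
\end{equation}

We claim that $\Theta_\infty(Y)\in\Y$ for every $Y$. The coefficients
$\sigma_m(a,\beta,c)$ and the operators $u^m_{\beta\gamma}$ are
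uniformly bounded, and $\pi_m$ converges in $\ell^1$. So it suffices to
show that for fixed $\beta$, $\gamma$, $\xi\in\H$ and $c<N$ we have
\begin{equation} \label{elimit}
(u_{cN}u^m_{\beta\gamma})\act\xi\to0\ \ \hbox{as}\ \ m\to\infty.
\end{equation}
The squared norm of (\ref{esym}) is a $q^{-2}$-multinomial coefficient,
which for fixed $\beta$ increases to a finite limit as $m\to\infty$.
Appending letters $N$ to a word creates no inversions. Hence
$$
\sup_{m\ge k}\|v^m_\beta-v^k_\beta\otimes e_N^{\otimes(m-k)}\|\to0\ \
\hbox{as}\ \ k\to\infty,
$$
and the same holds for $\gamma$. It follows that for large $k$ the
operator $u^m_{\beta\gamma}$ on $\H$ is close in norm to
$u^k_{\beta\gamma}u_{NN}^{m-k}$, uniformly in $m\ge k$. Fix $k$. By
(\ref{ecomm}) we can write
$u_{cN}u^k_{\beta\gamma}=\sum_{d<N}f_du_{dN}$ with $f_d\in\A$
independent of $m$. By (\ref{edefect}),
$$
\sum_{d<N}\|(u_{dN}u_{NN}^l)\act\xi\|^2
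=\|u_{NN}^l\act\xi\|^2-\|u_{NN}^{l+1}\act\xi\|^2,
$$
which tends to zero as $l\to\infty$, because the sequence
$\|u_{NN}^l\act\xi\|$ is decreasing. This proves (\ref{elimit}) and the
claim.

By Lemma~\ref{agree} the functional $\mu=\lambda_a\Theta_\infty$ does
not depend on $a$. On the other hand, applying $\lambda$ to
(\ref{eTheta}) with $b=a$ we get
$$
\lambda_a\Theta_m=\sum_ct_m(a,c)\lambda_c,\qquad
t_m(a,c)=\sum_\beta\pi_m(\beta)|\sigma_m(a,\beta,c)|^2.
$$
By (\ref{eR}), when $R_0^{-1}$ is applied to $e_i\otimes e_c$, the
resulting first letter is either $c$ or a larger letter $i$. So
$\sigma_m(a,\beta,c)=0$ for $c>a$, and
$\sigma_m(a,\beta,a)=q^{-\beta_a}$ for $a<N$. Passing to a further
subsequence we obtain
$$
\mu=\sum_{c\le a}t(a,c)\lambda_c,\qquad
t(a,a)=\lim_m\sum_\beta\pi_m(\beta)q^{-2\beta_a}>0\ \
\hbox{for}\ \ a<N.
$$
By induction on $a$ each of $\lambda_1,\dots,\lambda_{N-1}$ is a
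multiple of $\mu$. Being states, they coincide. \ep

\bpp{Theorem \ref{rigid}} By Lemma~\ref{average} and (\ref{etau}) the
functional $\tau_+$ is a linear combination of $\lambda_N$ and
$\lambda_{N-1}-\lambda_N$. By (\ref{eeigen}) we thus have
$$
\tau_+(L-q^N)(L-q^{N-2})=0.
$$
Put $\delta=\tau_+-\tau_-$. By Lemma~\ref{inverse} we have
$\delta L=\tau_+(L-q^N)$ and $L$ is invertible, so
$$
\delta L=q^{N-2}\delta.
$$
The reversed functor is also indecomposable. The same argument applied
to it gives $\delta L'=q^{N-2}\delta$. Since $\delta(1)=0$,
Lemma~\ref{inverse} now yields
$$
\delta=\delta L'L=q^{2N-4}\delta.
$$
As $N\ne2$, we conclude that $\delta=0$. \ep

\subsection{Arithmeticity}

We can now prove the main result.

\begin{thm} \label{main}
Let $q>1$, and let $G$ be $SU_q(N)$ or $U_q(N)$. Every unitary fiber
functor $F$ on $\Rep G$ is induced from a functor $F_H$ on a Levi
subgroup with indecomposable blocks. The block sizes $N_1,\dots,N_k$
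and the subspaces $F_H(V_i)\subset F(V)$ are uniquely determined by
$F$. Every block with $N_i\ne2$ is of Kac type.
\end{thm}

\bp Fix a model, and choose a decomposition
$s=s_1\oplus\dots\oplus s_k$ as in Lemma~\ref{factor} with $k$ maximal.
If a block $F_i$ were decomposable, then Lemma~\ref{split} applied to
$F_i$ would split $s_i$ further. So all the blocks are indecomposable.
The last statement follows from Theorem~\ref{rigid}.

Now suppose $F$ is induced from any $F_H$ with indecomposable blocks.
The projections onto the spaces $F_H(V_1)\oplus\dots\oplus F_H(V_i)$
are invariant, since $R_0(V\otimes p_jV)\subset p_jV\otimes V$. By
Lemma~\ref{split} the invariant projections form a chain. An invariant
projection lying strictly between two consecutive ones of the above
would make a block decomposable. So we have listed all the nonzero
invariant projections. This determines the spaces $F_H(V_i)$. The
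numbers $N_i$ are then determined by the values of $\tau_+$ on these
projections. \ep

\begin{cor} \label{arith}
Suppose $q^2+q^{-2}$ is not an integer. Then every unitary fiber
functor $F$ on $\Rep G$ is induced from a Levi subgroup with blocks of
size one and two, and
$$
\dim F(V)\le N+\lfloor N/2\rfloor(q+q^{-1}-2).
$$
If in addition $q+q^{-1}<3$, then $F$ is induced from the maximal
torus.
\end{cor}

\bp Suppose there is a block of size $M\ge3$. It is of Kac type, so the
quantum dimensions of the exterior powers of the fundamental
representation of $U_q(M)$ are integers. These are the elementary
symmetric functions of the numbers $q^{2a-M-1}$, $1\le a\le M$, whose
product is $1$. Hence the monic polynomial with roots $q^{2(a-b)}$,
$1\le a,b\le M$, has integer coefficients. So $q^2$ is an algebraic
integer, and every Galois automorphism maps it to $q^{2k}$ for some
integer $k\ne0$. The image $q^{2k(M-1)}$ of the root $q^{2(M-1)}$ is
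again a root, so $k=\pm1$. Therefore $q^2+q^{-2}\in\Z$, which is a
contradiction.

The fundamental representation of a block of size one is mapped to a
space of dimension one. For a block of size two this dimension lies
between $2$ and $[2]=q+q^{-1}$. This gives the inequality. If $[2]<3$,
then $F_H$ preserves classical dimensions, and $F$ factors through the
maximal torus by \cite{NY1}. \ep

These results apply to all compact quantum groups with the fusion rules
of $SU(N)$. By \cite{KW,Jo} the representation category of such a
quantum group is a twist of $\Rep SU_q(N)$, for some $q\ge1$, by a
$3$-cocycle on $\Z/N\Z$. The pull-back of this cocycle to the group
$\Z$, which grades $\Rep U_q(N)$, is a coboundary. So the quantum group
defines a unitary fiber functor on $\Rep U_q(N)$. If $q>1$ and $N\ge3$,
we conclude that either the quantum group is of Kac type and
$q^2+q^{-2}\in\Z$, or its Hecke symmetry is glued from Hecke symmetries
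of smaller rank.

\section{Functors of Kac type} \label{s3}

\subsection{Cubic tensors}

In this section $N=3$, and $q>1$ is such that $n=[3]=q^2+1+q^{-2}$ is
an integer. Then $[2]=\sqrt{n+1}$. For a tensor
$T\in(\C^n)^{\otimes3}$ define a map $\Phi_T$ on $\Mat_n(\C)$ by
$$
\Phi_T(x)_{ii'}=\sum_{j,k,k'}T_{ijk}\,x_{kk'}\,\overline{T_{i'jk'}}.
$$
Consider the conditions
\begin{equation} \label{eweb}
\Phi_T(1)=\sqrt{n+1}\;1,\qquad \Phi_T^*\Phi_T(x)=x+\Tr(x)1,
\end{equation}
where the adjoint is taken with respect to the Hilbert--Schmidt inner
product. Let $\nu\in V^{\otimes3}$ be an $SU_q(3)$-invariant vector
with $\|\nu\|^2=[2][3]$.

\begin{lem} \label{web}
There is a unitary fiber functor of Kac type on $\Rep SU_q(3)$ with
$F(V)=\C^n$ and $F(\nu)=T$ if and only if $T_{ijk}=T_{jki}$ and
{\rm(\ref{eweb})} holds.
\end{lem}

\bp We use Kuperberg's presentation of $\Rep SU_q(3)$ by
webs~\cite{K1}; see~\cite{E} for numerical values of $q$. It says that
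the tensor products of $V$ and $\bar V$ form the pivotal category
generated by two rotation invariant trivalent vertices, $\nu$ and
$\nu^*$, subject to three relations. A circle equals $[3]$, a bigon
equals $[2]$ times a strand, and a square equals the sum of its two
smoothings. (In \cite{K1} one of the vertices has the opposite sign,
which changes only the sign of the bigon.)

A functor of Kac type takes standard solutions of the conjugate
equations to the usual ones for Hilbert spaces. For $F(V)=\C^n$ the
circle relation then holds, and rotation invariance becomes
$T_{ijk}=T_{jki}$. The bigon and the square are $\Phi_T(1)$ and
$\Phi_T^*\Phi_T$, so the remaining two relations become (\ref{eweb}).
The functor defined by such a tensor preserves adjoints on the
generators, so it is unitary. \ep

\subsection{Equiangular lines}

Put $\zeta=e^{2\pi i/n}$. For a unit vector $\psi\in\ell^2(\Z/n\Z)$ and
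$a,b\in\Z/n\Z$ set
$$
\chi(a,b)=\sum_y\zeta^{by}\psi(y)\overline{\psi(y+a)}.
$$
The vector $\psi$ is called {\it fiducial} if $|\chi(a,b)|^2=1/(n+1)$
for all $(a,b)\ne(0,0)$. This means that its orbit under the Heisenberg
group is a system of $n^2$ equiangular lines, also known as a SIC-POVM.
Zauner~\cite{Z} conjectured that fiducial vectors with a symmetry of
order three exist for all $n$. Our parameter $q^2$ is the quadratic
unit of trace $n-1$, which also governs the arithmetic of these
lines~\cite{AFMY}.

\begin{thm} \label{sic}
Let $n=q^2+1+q^{-2}>3$ be an integer, and let
$\psi\in\ell^2(\Z/n\Z)$ be a unit vector.

{\rm(i)} Suppose $n$ is prime to $3$, and $\omega\in\Z/n\Z$ satisfies
$\omega^2+\omega+1=0$ and $\psi(\omega y)=\psi(y)$ for all $y$. Then
the tensor
$$
T_{ijk}=(n+1)^{1/4}\,\delta_{i+j+k,0}\,\psi(i+\omega j+\omega^2k)
$$
defines a unitary fiber functor of Kac type on $\Rep SU_q(3)$ if and
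only if $\psi$ is fiducial.

{\rm(ii)} If $n$ is odd and $\psi$ is fiducial, then the representation
category of the adjoint form $PSU_q(3)$ has a unitary fiber functor of
Kac type.
\end{thm}

\bp Let $\alpha_1,\alpha_2,\alpha_3\in\Z/n\Z$ have invertible pairwise
differences, and put
$$
T_{ijk}=(n+1)^{1/4}\,\delta_{i+j+k,0}\,
\psi(\alpha_1i+\alpha_2j+\alpha_3k).
$$
The matrices $x^{a,b}$ with entries
$x^{a,b}_{kk'}=\delta_{k',k+a}\zeta^{bk}$ form an orthogonal basis in
$\Mat_n(\C)$. In the sum defining $\Phi_T(x^{a,b})_{ii'}$ we have
$k=-i-j$ and $k'=-i'-j$. Taking
$y=(\alpha_1-\alpha_3)i+(\alpha_2-\alpha_3)j$ as the summation variable
we get
$$
\Phi_T(x^{a,b})_{ii'}=\sqrt{n+1}\;
\chi\Big((\alpha_3-\alpha_1)a,\frac{b}{\alpha_3-\alpha_2}\Big)\,
\delta_{i,i'+a}\,\zeta^{bi(\alpha_1-\alpha_2)/(\alpha_2-\alpha_3)}.
$$
Thus $\Phi_T(1)=\sqrt{n+1}\;1$, and the matrices $\Phi_T(x^{a,b})$ are
mutually orthogonal. Hence $\Phi_T^*\Phi_T$ is diagonal in the basis
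$x^{a,b}$, and its eigenvalues are the numbers $(n+1)|\chi|^2$. The map
$x\mapsto x+\Tr(x)1$ has eigenvalue $n+1$ on $x^{0,0}=1$ and eigenvalue
$1$ on the other basis elements. So (\ref{eweb}) holds if and only if
$\psi$ is fiducial.

In case (i) take $(\alpha_1,\alpha_2,\alpha_3)=(1,\omega,\omega^2)$.
The differences are invertible, as $(1-\omega)(1-\omega^2)=3$. A cyclic
shift of the indices multiplies the argument of $\psi$ by
$\omega^{\pm1}$, so $T_{ijk}=T_{jki}$. Now apply Lemma~\ref{web}.

In case (ii) take $(\alpha_1,\alpha_2,\alpha_3)=(1,-1,0)$. The three
cyclic shifts of $T$ are tensors of the same form, so they all satisfy
(\ref{eweb}). Consider the tensor category of finite dimensional
Hilbert spaces bigraded by $\Z/3\Z$, and its object consisting of a
copy of $\C^n$ in each bidegree $(r,r+1)$. The three shifts together
form a rotation invariant vertex for this object, and it satisfies the
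web relations. As in Lemma~\ref{web} we get a unitary tensor functor
from $\Rep SU_q(3)$ to this category. It takes representations of
$PSU_q(3)$ to diagonal objects, and the component of bidegree $(0,0)$
is a unitary fiber functor on $\Rep PSU_q(3)$. It takes
$V\otimes\bar V$ to a space of dimension $n^2=[3]^2$, so it is of Kac
type. \ep

For $n=7$, that is, $q=1+\sqrt2$, a suitable vector was found by
Appleby~\cite{Ap}. We include a verification.

\begin{lem} \label{seven}
Let $h=-\sqrt{1+\sqrt2}$ and $x=-\sqrt2\,h$, and choose $z\in\C$ with
$|z|=1$ and $z+\bar z=h$. Then the normalization of
$$
(\psi(0),\dots,\psi(6))=(x,z,z,\bar z,z,\bar z,\bar z)
$$
is fiducial, and $\psi(2y)=\psi(y)$ for all $y\in\Z/7\Z$.
\end{lem}

\bp The last statement is clear. Put
$$
\Gamma(a,l)=\sum_y\psi(y)\,\overline{\psi(y+a)}\,\overline{\psi(y+l)}\,
\psi(y+a+l).
$$
Since $|\chi(a,b)|^2=\sum_l\zeta^{-bl}\Gamma(a,l)$, we have to check
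that $\Gamma(a,l)=\frac18(\delta_{a,0}+\delta_{l,0})\|\psi\|^4$. We
have $x^2=2+2\sqrt2$, so $\frac18\|\psi\|^4=9+4\sqrt2$. Accordingly,
$$
\Gamma(0,0)=x^4+6=18+8\sqrt2,\qquad
\Gamma(0,l)=2x^2+5=9+4\sqrt2\ \ \hbox{for}\ \ l\ne0.
$$
The symmetries
$\Gamma(a,l)=\Gamma(l,a)=\Gamma(2a,2l)=\overline{\Gamma(a,-l)}$ reduce
the case $a,l\ne0$ to the pairs $(1,1)$ and $(1,2)$. For these we find
\begin{align*}
\Gamma(1,1)&=x^2+x(z+\bar z)+z^2+\bar z^2+z^4+\bar z^4
=x^2+xh+h^4-3h^2,\\
\Gamma(1,2)&=x(z+\bar z+z^3+\bar z^3)+1+z^2+\bar z^2
=xh(h^2-2)+h^2-1.
\end{align*}
Both vanish, since $h^2=1+\sqrt2$ and $xh=-2-\sqrt2$. \ep

\begin{cor} \label{example}
Let $q=1+\sqrt2$.

{\rm(i)} There is a compact quantum group of Kac type, with a
fundamental representation of dimension $7$, which is monoidally
equivalent to $SU_q(3)$. Its discrete dual is infinite and has
property~{\rm(T)}.

{\rm(ii)} For every $N\ge3$ there is a unitary fiber functor on
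$\Rep SU_q(N)$ which is not induced from a Levi subgroup with blocks of
size at most two.
\end{cor}

\bp Theorem~\ref{sic}(i) with $\omega=2$ and Lemma~\ref{seven} give a
fiber functor of Kac type. By Tannaka--Krein duality it defines the
quantum group in (i). Its algebra of functions is generated by the
entries of a unitary $7\times7$ matrix $v$ such that $v\otimes v\otimes
v$ fixes $T$. The dual of $SU_q(3)$ has central property~(T)
by~\cite{A}. This property depends only on the representation category,
and for quantum groups of Kac type it is equivalent to
property~(T)~\cite{A,PV}.

For (ii) compose our functor with restriction to the subgroup $SU_q(3)$
in the upper left corner of $SU_q(N)$. The result is induced from the
Levi subgroup with blocks of size $3,1,\dots,1$. The first block is of
Kac type, so it is indecomposable. By the uniqueness part of
Theorem~\ref{main} this decomposition cannot be replaced by one with
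blocks of size at most two. \ep

So the assumption on $q$ in Corollary~\ref{arith} cannot be dropped,
even for $q+q^{-1}<3$. Another vector satisfying the assumptions of
Theorem~\ref{sic}(i) is given in~\cite{Ap} for $n=19$, that is, for
$q=2+\sqrt5$. Zauner's conjecture predicts one for every prime
$n\equiv1\pmod3$. Similarly, by part (ii) every fiducial vector in an
odd dimension $n>3$ gives a quantum group of Kac type monoidally
equivalent to $PSU_q(3)$.

\subsection{Equivariant vector bundles}

Let $G=SU_q(N)$ act ergodically on a unital C$^*$-algebra $B$. The
finitely generated equivariant Hilbert $B$-modules form a semisimple
module category over $\Rep G$, which together with the object $B$
determines the action~\cite{DY}. The equivariant $K$-group $K^G_0(B)$
of~\cite{NT1} is free abelian on the simple objects of this category.
If $K_0^G(B)\cong\Z$, then $B$ is the only simple object. The module
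structure is then a unitary fiber functor $F$, and $B$ is the
completion of $\B_F$. A representation $W$ acts on $K_0^G(B)$ as
multiplication by $\dim F(W)$.

\begin{cor}
Every ergodic action of $G=SU_q(N)$, $q>1$, with $K_0^G(B)\cong\Z$ is
induced from an ergodic action of a Levi subgroup with the same
property. If $q^2+q^{-2}\notin\Z$, the subgroup can be chosen with
blocks of size at most two. On the other hand, for $N=3$ and
$q=1+\sqrt2$ there is such an action which is not induced from any
proper Levi subgroup. For this action every representation acts on
$K^G_0(B)$ by its quantum dimension.
\end{cor}

\bp Suppose $F$ is induced from $F_H$. The assignment
$s^W\mapsto u^W_{12}s^{W|_H}_{13}$ defines an equivariant
$*$-homomorphism from $\B_F$ to the algebra induced from $\B_{F_H}$. It
preserves the faithful $G$-invariant states, so it is injective. By
Frobenius reciprocity an irreducible representation $W$ has
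multiplicity $\dim F(W)$ in both algebras, so it is surjective. The
first two statements now follow from Theorem~\ref{main} and
Corollary~\ref{arith}.

Conversely, if $B$ is induced from an action of $H$, then its module
category is the restriction of a module category over $\Rep H$. So $F$
is induced from a functor on $\Rep H$, and it is decomposable when
$H\ne G$. By Lemma~\ref{split} this is impossible for the functor in
Corollary~\ref{example}(i). \ep

\end{document}
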